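\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\uu}{\mathfrak{u}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Quotients by Compact Linear Groups That Are Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the orbit space of a representation of an arbitrary compact Lie group is a manifold. It is a homology manifold exactly when every isotropy group is generated by subgroups of four kinds: cyclic rotation groups, Hopf circles, Hopf three-spheres and binary icosahedral groups. With a single exception, it is then homeomorphic to Euclidean space. This decides when the orbit space of any smooth compact group action is a topological manifold. We also show that cup products vanish in the quotient of a sphere by a linear torus of rank at least two.
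\end{abstract}

\section{Introduction}

Suppose a compact Lie group acts smoothly on a manifold. When is the orbit space again a topological manifold? By the slice theorem it is enough to answer this for $V/G$, where $V$ is a Euclidean space and $G$ is a closed subgroup of $O(V)$. Since $V/G$ is the cone over $X=S(V)/G$, this is a question about quotients of spheres.

Hughes and Swartz \cite{HS} start from this question and settle it for tori: $X$ is a sphere exactly when the matroid of weights is a direct sum of circuits. See also \cite{AG}. For finite groups the answer is due to Mikha\^{\i}lova \cite{Mik} and Lange \cite{L1,L2}. Styrt treated groups whose identity component is a torus \cite{S1,S2}, and obtained partial results for three-dimensional groups and for irreducible representations of classical simple groups \cite{S3,S4}. We know of no earlier criterion that covers all compact groups.

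Here we give one. Four free linear actions on spheres have a homology sphere as quotient: $\Z_m$ on $S^1$, $U(1)$ on $S^3$, $Sp(1)$ on $S^7$, and the binary icosahedral group on $S^3$. We allow the circle to have any two nonzero weights. An open subgroup of an isotropy group is called \emph{elementary} if it acts on the slice in one of these ways, up to a trivial summand. Our main result, Theorem \ref{main}, says that \emph{$V/G$ is a homology manifold if and only if every isotropy group is generated by elementary subgroups.} In that case $V/G$ is homeomorphic to Euclidean space, unless $G$ is the binary icosahedral group acting on $\R^4$. Elementary subgroups thus play the part that reflections play in the Chevalley--Shephard--Todd theorem.

The main difficulty is to show that $X$ is a homology sphere once it is known to be a homology manifold. By Poincar\'e duality it suffices to show that cup products vanish. When $V$ is reducible, $X$ is either a join or a union of two contractible sets. When only a normal subgroup is reducible, we cut $X$ along the vectors with singular Gram matrix and study the soul of the complement. Estimates with the Dynkin index reduce all other infinite groups to a few small representations. For finite groups we rely on the theorem of Mikha\^{\i}lova and Lange. Along the way we find the cohomology ring of a torus quotient, which is Problem 1 of \cite{HS}.

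\section{Background and Notation}

\subsection{Slices and boundary}

For general facts about compact transformation groups see \cite{Bre}. Throughout, $G\subseteq O(V)$ is closed, with identity component $G^0$ and Lie algebra $\g$, and $X=S(V)/G$. Statements about an action that is not faithful refer to the image of the group. ``Generated'' means topologically generated. We write $G_*$ for the subgroup generated by the isotropy groups of nonzero vectors. If $\dim V\ge3$, then $\pi_1(X)=G/G_*G^0$ \cite{Arm}. The action is \emph{almost free} if $G_v$ is finite for all $v\ne0$.

The \emph{slice} at $v$ is $N_v=(\g v)^\perp$, and $N'_v$ is the orthogonal complement of $N_v^{G_v}$ in $N_v$. If $v$ is a generic fixed vector of a subgroup $E$, then $N_v^E=N_v^{G_v}$. We say that $V/G$ \emph{has boundary} if some $G_v$ is transitive on a nonempty sphere $S(N'_v)$. This is boundary in the sense of Alexandrov geometry, so it depends only on the orbits. For $g\in G$ and $\xi\in\g$ put
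$$\kappa(g)=\codim V^g-\codim\g^g,\qquad \delta(\xi)=\tfrac12\bigl(\codim V^\xi-\codim\g^\xi\bigr).$$
The first function appears in \cite{S1,S2}, and similar counts are used in \cite{GL}. Since $V\cong\g/\g_v\oplus N_v$ as a $G_v$-module, both functions can be computed in the slice at any fixed vector.

\begin{lemma}\label{bdry}
\begin{enumerate}
\item If $V/G$ has boundary, then $X$ is contractible. If not, then the principal isotropy group is trivial, and $\dim V/G\ge3$ when $G$ is infinite.
\item $V/G$ has boundary if and only if $\kappa(g)\le1$ for some $g\neq1$ or $\delta(\xi)\le1$ for some $\xi\ne0$. In particular, if $H\subseteq G$ and $V/H$ has boundary, then so does $V/G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions are the soul theorem in positive curvature and Wilking's isotropy lemma \cite{Per,Wil}. If $\dim V/G=2$ and there is no boundary, then $S(V)$ fibers over a circle, so $V=\R^2$ and $G$ is finite.

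Suppose there is no boundary, and let $v$ be generic in $V^g$. Then $\kappa(g)\ge\dim N'_v-\dim G_v\ge2$. In the same way $2\delta(\xi)\ge3$. Conversely, an element of a principal isotropy group has $\kappa\le0$. If that group is trivial and there is boundary, then some $(G_v,N'_v)$ is $(\Z_2,\R)$, $(U(1),\C)$ or $(Sp(1),\HH)$. These give $\kappa=1$ or $\delta=1$.
\end{proof}

\subsection{Homology manifolds and cup products}

Our orbit spaces are triangulable. Homology manifolds are integral and have no boundary. The cone $V/G$ is one exactly when $X$ is a homology manifold with the homology of a sphere, and a product is one exactly when both factors are.

We use two theorems of Oliver \cite{O1,O2}. The quotient of an acyclic finite-dimensional $G$-complex with finitely many orbit types is acyclic. For $H\subseteq G$, the map $H^*(X)\to H^*(S(V)/H)$ is injective over any field in which $\chi(G/H)\ne0$.

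We say that \emph{products vanish} in a space if all cup products of classes of positive degree are zero. This holds if the space is covered by two open sets on which all such classes restrict to zero. In particular it holds for joins. By Poincar\'e duality, a closed simply connected homology manifold in which products vanish modulo every prime is a homology sphere.

\begin{proposition}\label{torus}
Let $T\subseteq O(V)$ be a torus of rank $r\ge2$. Then products vanish in $H^*(S(V)/T;\Z)$.
\end{proposition}

\begin{proof}
If $V^T\ne0$, then the quotient is a join, so we may assume $V=\C^n$. By \cite{HS} the reduced cohomology is free and lies in the degrees $r-1+2k$. Doubling the argument of each coordinate induces a self-map $\psi$ of the quotient. We claim, for every $r\geq 0$ and allowing zero weights, that the only eigenvalue of $\psi^*$ on $\tilde H^{r-1+2k}$ is $2^k$.

For $r=0$ this says that $\psi$ has degree $2^n$. Otherwise choose a nonzero weight. If it is a coloop, the quotient is contractible. If not, the quotient is the mapping cone of a map $N\to R$ \cite[Section 4.1]{HS}. Here $R$ is a quotient of $S^{2n-3}$ of rank $r$, and $N$ has the rational cohomology of one of rank $r-1$. The map $\psi$ respects this structure, so the claim follows by induction from the exact sequence.

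A product of classes with eigenvalues $2^k$ and $2^l$ has degree $2(r-1)+2(k+l)$. For $r\ge2$ the eigenvalue $2^{k+l}$ does not occur in that degree.
\end{proof}

\subsection{Linear groups}

A \emph{Poincar\'e group} is the binary icosahedral group acting on $\HH$ by left multiplication. A \emph{rotation} is an orthogonal map whose fixed space has codimension two.

\begin{theorem}\cite{Mik,L1,L2}\label{lange}
Let $G$ be finite. Then $V/G$ is a homology manifold if and only if $G$ is a product of a group generated by rotations and of Poincar\'e groups, acting on orthogonal subspaces. In that case $V/G$ is homeomorphic to $V$, unless $G$ is a Poincar\'e group and $V=\R^4$.
\end{theorem}

We also need two facts of Kostant and Zarhin \cite[Chapter 1]{Katz}. A connected irreducible subgroup of $SO(n)$ containing the circle of rotations of one plane is $SO(n)$ or $U(n/2)$. A connected irreducible subgroup of $SU(n)$ whose Lie algebra has an element with an eigenvalue of multiplicity $n-1$ is $SU(n)$.

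For $\F=\R,\C,\HH$ we write $U_\F(n)$ for $O(n),U(n),Sp(n)$.

\begin{lemma}\label{square}
Let a closed subgroup $K\subseteq U_\F(n)$ act on $j$ copies of $\F^n$, and suppose the quotient has boundary. Then $j\le n$. If $j=n$, then $K=U_\F(n)$. If $j=n-1$, $\F=\R$ and $K\subseteq SO(n)$, then $K=SO(n)$.
\end{lemma}

\begin{proof}
Let the fixed space of $g$ have codimension $d$ in $\F^n$. Then
$$\kappa(g)\ge d(j-n+d)\dim\F-\codim\uu_\F(d)^g,$$
with equality only if $\kk$ contains the orthogonal complement of $\uu_\F(n)^g$. The same holds for $2\delta(\xi)$. The last term is at most $\binom d2-\lfloor d/2\rfloor$, $d(d-1)$ or $2d^2$, according to $\F$.

So $\kappa\le1$ or $\delta\le1$ is impossible for $j>n$. For $j=n$ it forces equality and $d=1$. In the last case it forces equality and $\xi$ with $d=2$. Each time, $g$ or $\xi$ together with the orthogonal complement generates the stated group.
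\end{proof}

\section{Elementary Subgroups}

A subgroup $E\subseteq G$ is \emph{elementary} if, for some $v$, we have $G_v^0\subseteq E\subseteq G_v$ and $N_v=W\oplus N_v^E$, where $(E,W)$ is one of the following.
\begin{itemize}
\item[(R)] $\Z_m$, $m\ge2$, acting on $\R^2$ by rotations.
\item[(C)] $U(1)$ acting faithfully on $\C^2$ with two nonzero weights.
\item[(Q)] $Sp(1)$ acting on $\HH^2$ by scalar multiplication.
\item[(P)] A Poincar\'e group acting on $\HH$.
\end{itemize}
If this holds for one $v$, then it holds on the open dense subset of $V^E$ where $G_v^0=E^0$. So if the principal isotropy group is trivial, the elementary subgroups of $G$ that lie in $G_w$ are exactly those of the slice representation at $w$. The same definition applies to isometric actions on manifolds.

\begin{lemma}\label{split}
Let $G$ act on $V_1\times M$, where $V_1$ is a representation with kernel $K$, the quotient $V_1/G$ has no boundary, and $M$ is a Riemannian $G$-manifold. Let $E\not\subseteq K$ be elementary. Then, for some $x\in M^E$, the group $E$ acts trivially on the normal space of $Kx$ at $x$. If $M$ is a representation and $M/K$ has no boundary, then $E$ acts trivially on $M$.
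\end{lemma}

\begin{proof}
Choose the defining point $(v,x)$ of $E$ with $v$ generic in $V_1^E$, and put $L=G_v$. Its slice is isomorphic to $N_1\oplus N_2$, where $N_1$ is the slice of $V_1$ at $v$ and $N_2$ is the normal space of $Lx$. The principal isotropy group of $V_1$ is $K$, so $E$ acts nontrivially on $N_1$. If it also acted nontrivially on $N_2$, then $W$ would split. Its part in $N_1$ would be $(\Z_2,\R)$, $(U(1),\C)$ or $(Sp(1),\HH)$, and $V_1/G$ would have boundary. Hence $W\subseteq N_1$.

Now $L/K$ acts faithfully on $W$ without boundary. By Lemma \ref{bdry} its dimension is at most $0,1,5,1$ in the four cases. Let $\mathfrak e$ be the Lie algebra of $E$. Then $\lf/(\kk+\mathfrak e)$ has dimension at most $0,0,2,1$, so $E$ acts trivially on it. The normal space of $Kx$ is the sum of $N_2$ and a quotient of $\lf/(\kk+\mathfrak e)$. This proves the first claim.

In the linear case it follows that $K$-invariant polynomials on $M$ are $E$-invariant. So $KE$ has the same orbits as $K$, and $M/KE$ has no boundary. Since $E$ lies in a principal isotropy group of $KE$, it acts trivially.
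\end{proof}

\begin{corollary}\label{product}
Suppose $V/G$ has no boundary and $G$ is generated by elementary subgroups. Let $V=V_1\oplus V_2$ be an invariant decomposition. If $V_1/G$ has no boundary, then $V/G=V_1/G\times V_2/G$.
\end{corollary}

\begin{proof}
By Lemma \ref{split}, each elementary subgroup acts trivially on $V_1$ or on $V_2$.
\end{proof}

We will prove the following two statements together, by induction on $\dim V$.
\begin{itemize}
\item[\bf(A)] If $V/G$ has no boundary, $X$ is a homology manifold and $G=G_*$, then $X$ is a homology sphere.
\item[\bf(B)] If $V/G$ is a homology manifold, then $G$ is generated by elementary subgroups.
\end{itemize}
Until the induction is complete we assume both in smaller dimensions. We also assume that $V/G$ has no boundary and that $X$ is a homology manifold. For $v\ne0$, the quotient $N'_v/G_v$ is then a homology manifold, and $G_v$ is generated by elementary subgroups.

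\begin{lemma}\label{rankone}
Let $H\subseteq O(N)$ be infinite and almost free, and suppose $N/H$ has no boundary.
\begin{enumerate}
\item If $S(N)/H$ is a rational homology sphere, then $(H^0,N)$ has type {\rm(C)}, {\rm(Q)} or one of the following.

{\rm(S)} $SU(2)$ acting on $\Sym^3\C^2$.

{\rm(O)} A circle with three weights, inverted by some element of $H$.
\item If $H$ is generated by finite elementary subgroups, then one of them does not centralize $H^0$. If moreover $H^0$ is a circle with $k$ weights, then $k\le3$. When $k=3$, that subgroup is generated by an antilinear involution $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H^0$ has rank one, and $H^*(S(N)/H^0;\Q)=\Q[x]/(x^k)$ with $k\ge2$. The class $x$ has degree $2$ for a circle and degree $4$ for $SU(2)$. It is fixed by $H$, except that an element inverting the circle changes its sign. This gives the first part.

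Only finitely many finite elementary subgroups centralize $H^0$, since there are finitely many orbit types. A finite conjugation-invariant set of elements of finite order generates a finite group (Dietzmann's lemma). So some elementary subgroup does not centralize $H^0$. If $H^0$ is a circle, this subgroup is not perfect, so it has type (R). Its generator $s$ is antilinear and $\kappa(s)=2$. Thus $k\le\codim N^s=3$, and equality makes $s$ an involution.
\end{proof}

A \emph{minimal algebra} is a minimal element among the nonzero algebras $\g_v$, $v\ne0$. We always take $v$ generic in its fixed space. Then $G_v$ is almost free on $N'_v$, so the algebra has type (C), (Q), (S) or (O). In each case $\delta(\xi)\le3$ for $0\neq\xi\in\g_v$.

Its \emph{associated elementary subgroup} is $G_v^0$ in types (C) and (Q), a subgroup of order three of $G_v^0$ in type (S), and $\langle s\rangle$ in type (O). If this subgroup acts trivially on a $G^0$-invariant subspace, then so does $\g_v$.

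\begin{lemma}\label{span}
If $G$ is not almost free, then the minimal algebras span $\g$.
\end{lemma}

\begin{proof}
If $\rk G\ge2$, then the kernels of the weights span a Cartan subalgebra, and each of them kills a weight vector. If $\rk G=1$, then a maximal torus fixes a nonzero vector. So the $\g_v$ with $v\ne0$ span $\g$. If $\g_v$ is not minimal, repeat the argument in the complement of $N_v^{G_v^0}$ in $N_v$.
\end{proof}

\section{Reducible, Finite and Almost Free Actions}

In this section and the next two we prove (A). So $G=G_*$, and $G$ is generated by elementary subgroups that fix nonzero vectors. We may assume $\dim V\ge3$, so $X$ is simply connected. Hence (A) holds if $\dim X\le3$, or if $\dim X=4$ and $H^2(X;\Q)=0$.

\begin{proposition}\label{easy}
{\rm(A)} holds if $V$ is reducible or if $G$ is almost free.
\end{proposition}

\begin{proof}
Let $V=V_1\oplus V_2$. If some $V_i/G$ has no boundary, then $X$ is a join by Corollary \ref{product}. Otherwise both $S(V_i)/G$ are contractible. Their complements cover $X$, and the complement of each retracts onto the other. Either way products vanish.

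Next let $G$ be finite and irreducible. By Theorem \ref{lange} we need only exclude a subgroup $E$ of type (P) with $W\ne V$. Its normal closure $H$ is generated by the conjugates of an element $g\in E$ with eigenvalues $1$ and $e^{\pm\pi i/5}$. Such elements cannot permute the blocks of a system of imprimitivity, so each complex constituent of $H$ is primitive. Blichfeldt's theorem \cite[Chapter 14]{Isa} says that, in a primitive group, an element whose eigenvalues all lie at angle less than $\pi/3$ from one of them is scalar. So on each constituent $g$ is trivial or has no fixed vector. Hence $W$ is $H$-invariant, and its distinct translates are orthogonal. No elementary subgroup can permute these four-dimensional spaces nontrivially. So $W$ is $G$-invariant, a contradiction. A similar splitting is proved in \cite{L2}.

Finally let $G$ be infinite and almost free. By Lemma \ref{rankone}, some finite elementary $E$ does not centralize $G^0$. If $G^0$ is a circle, then either $\dim X=2$, or $\dim X=4$ and $H^2(X;\Q)=0$.

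Let $G^0=SU(2)$, and let $e\in E$ act nontrivially on $\g$. Some commutator of $e$ with an element of $G^0$ has infinite order, and so fixes no nonzero vector. Hence $\dim V'\le2\codim (V')^e$ for every subspace $V'$ invariant under $G^0E$. As an $E$-module, $V$ is the sum of $\g$, $W$ and a trivial module. In type (R), taking $V'=V$ gives $\dim V\le8$. In type (P), the central involution centralizes $G^0$, so we may take $V'=W^\perp$. Again $\dim V\le8$. So $X$ is a finite quotient of a rational homology $4$-sphere.
\end{proof}

From now on $V$ is irreducible and $G$ is not almost free. A maximal torus $T$ has rank at least two or fixes a nonzero vector. Products vanish in $S(V)/T$ in both cases, by Proposition \ref{torus} or because it is a join. By the transfer, \emph{$X$ is a rational homology sphere.}

\section{Gram Matrices}

\subsection{Cutting along degenerate vectors}

We consider spaces $A$ of symmetric operators on $V$ that are normalized by $G$ and have one of two forms, with $m\ge2$.
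\begin{itemize}
\item[(I)] $V=V_1\oplus\dots\oplus V_m$ with $\dim V_i\ge2$, and $A$ is spanned by the orthogonal projections onto the blocks $V_i$.
\item[(II)] $V=\Hom_\F(\F^m,\F^n)$, and $A$ consists of the Hermitian $m\times m$ matrices.
\end{itemize}
Let $A_0$ be the traceless part of $A$. Let $K$ be the kernel of the action of $G$ on $A$. In case (II) we have $K\subseteq U_\F(n)$. The \emph{Gram matrix} $\mu(v)\in A$ is $(|v_i|^2)$ or $v^*v$, and $\mu_0(v)$ is its traceless part. Call $v$ \emph{degenerate} if $\mu(v)$ is singular.

Put $\Phi=\mu^{-1}(1)$. Polar decomposition identifies the nondegenerate vectors equivariantly with $A\times\Phi$. The normalizer of $A$ in $O(V)$ is transitive on $\Phi$, so $\Phi$ has a $G$-invariant metric of nonnegative curvature. By the soul theorem \cite{Per,Pet}, if $\Phi/G$ is connected, then it has a $1$-Lipschitz deformation retraction onto a compact convex subset $\Sigma$ without boundary.

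\begin{lemma}\label{soul}
$\Sigma$ is a homology manifold.
\end{lemma}

\begin{proof}
Let $k=\dim\Sigma>0$, and let $f\in\Phi$ lie over a point of $\Sigma$. Put $H=G_f$, and let $N\subseteq N_f$ be the slice in $\Phi$. The tangent cone of $\Sigma$ is a cone $C\subseteq N/H$. Its link $C'$ has no boundary, so $\tilde H^{k-1}(C';\Z_2)\ne0$ \cite{GP}. Rescaling the retraction and passing to a limit gives a $1$-Lipschitz retraction $\rho:N/H\to C$.

Let $L\subseteq N$ be the closed convex hull of the preimage $\tilde C$ of $C$. Suppose $y\in L$ and $\rho(y)=0$. Then $|c|\le|y-c|$ for all $c$ in the cone $\tilde C$. So $\langle y,c\rangle\le0$ on $L$, and $y=0$. It follows that $C'$ is a retract of $(L\cap S(N))/H$, which is therefore not contractible.

A convex cone that is not a subspace contains an $H$-fixed vector whose negative it omits, and its unit vectors contract to this direction. So $L$ is a subspace, and $L/H$ has no boundary. By Corollary \ref{product}, $L/H$ is a factor of the homology manifold $N_f/H$. Thus $S(L)/H$ is a homology sphere, and its retract $C'$ has the homology of $S^{k-1}$. Since $\Sigma$ is locally homeomorphic to its tangent cones \cite{Per}, the lemma follows.
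\end{proof}

For $0\ne b\in A_0$, let $V_b\subseteq V$ be the eigenspace of the largest eigenvalue of $b$.

\begin{proposition}\label{gram}
{\rm(A)} holds if $K$ is infinite and one of the following is true.
\begin{itemize}
\item[\rm(H1)] Every $V_b/K$ has boundary.
\item[\rm(H2)] $A_0/G$ has boundary, and every $V_b/G_b$ has boundary.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Z\subseteq X$ be the image of the degenerate unit vectors, and put $B=S(A_0)/G$. The complement $X-Z$ deformation retracts onto $\Phi/G$. Consider
$$\tilde Z=\{(v,b)\in S(V)\times S(A_0):v\in V_b\}/G.$$
The fibers of $\tilde Z\to B$ are the contractible spaces $S(V_b)/G_b$. The fibers of $\tilde Z\to Z$ are quotients of the compact convex sets $\{a\in A:a\ge0,\ \mathrm{tr}\,a=1,\ av=0\}$. By the Vietoris--Begle theorem both maps are isomorphisms in cohomology. Since $\langle b,\mu_0(v)\rangle>0$ on $\tilde Z$, the maps given by $b$ and $\mu_0(v)$ are homotopic. Hence $\mu_0:Z\to B$ is an isomorphism in cohomology.

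\smallskip
\emph{Case 1: $A_0/G$ has boundary.} Then $Z$ is acyclic. By duality, $H_i(X-Z)\cong H_i(X)$ for $i<\dim X$, and the other homology groups of $X-Z$ vanish. So $\Sigma$ is connected and rationally acyclic, with $H_1(\Sigma)=0$. By Lemma \ref{soul} it is a closed orientable homology manifold. It must be a point, so $X$ is a homology sphere.

\smallskip
\emph{Case 2: $A_0/G$ has no boundary.} Then (H1) holds. Suppose first that $\Phi/K$ is empty or disconnected. This happens only in case (II), with $m>n$, or with $m=n$, $\F=\R$ and $K\subseteq SO(n)$. By Lemma \ref{square}, either $m=n+1$ and $K=U_\F(n)$, or $K=SO(n)$. The maps $\mu_0$ and $(\mu_0,\det)$ give equivariant homeomorphisms
\begin{equation}\label{linear}
\Hom_\F(\F^{n+1},\F^n)/U_\F(n)\cong A_0,\qquad \Hom(\R^n,\R^n)/SO(n)\cong A_0\oplus\R.
\end{equation}
So $X$ is the quotient of a smaller sphere by $G/K$, which is still generated by isotropy groups. We are done by induction.

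Now let $\Phi/K$ be nonempty and connected. Let $E\not\subseteq K$ be elementary, and let $v$ be generic in $V^E$. We claim that $v$ is nondegenerate. Suppose it is not. Let $M$ be the sum of the blocks where $v$ vanishes in case (I), and $\Hom_\F(\ker v,(\mathrm{im}\,v)^\perp)$ in case (II). Let $A'$ be the compression of $A$ to these blocks, or to $\ker v$. Then $0\ne M\subseteq N_v$. Since $v$ has maximal rank in $V^E$, we have $M^E=0$, so $M\subseteq W$.

The differential of $\mu_0$ at $v$ kills $M$ and has cokernel $A'/\R$. So the nontrivial part $P$ of the $E$-action on the slice of $A_0$ at $\mu_0(v)$ embeds in $W/M\oplus A'/\R$. Also $P\ne0$, since $E\not\subseteq K$.

If $E$ acts trivially on $A'$, then $P$ is a proper summand of $W$. If not, then $\dim M\ge4$, because blocks have dimension at least two and $m\le n$. This excludes type (R). Type (P) is excluded since $\dim M=4$ gives $\dim A'/\R\le2$. So $E$ is connected, we are in case (II), $\dim_\F\ker v=2$ and $\dim A'/\R\le3$. Moreover $M=W$, since $Sp(1)$ does not act nontrivially through $O(2)\times O(2)$. Thus $P$ is $\R^2$ or $\R^3$. In every case $\kappa\le1$ or $\delta\le1$ on $A_0$, a contradiction.

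We may therefore apply Lemma \ref{split} to $A\times\Phi$. It shows that $E$ acts trivially on an open subset of $\Phi/K$, and so on all of it by analyticity. Hence $\Phi/G=\Phi/K$, and $G=KG_f$ for any $f\in\Phi$.

Projection onto some $V_b$ shows that $\Phi/K\to X$ factors, up to homotopy, through the contractible space $S(V_b)/K$. So classes of positive degree vanish on $X-Z$. Next, $b\mapsto(b-\lambda_{\min}(b))^{1/2}f$ is $G_f$-equivariant. After normalizing, it defines a section of $\mu_0:Z\to B$. This section is null-homotopic in $X$, as we may deform the operator to the identity. So classes of positive degree also vanish near $Z$. Therefore products vanish in $X$.
\end{proof}

\subsection{Reducible identity component}

\begin{proposition}
{\rm(A)} holds if $G^0$ is reducible.
\end{proposition}

\begin{proof}
If $G^0$ is isotypic, let $A$ be the space of symmetric operators commuting with $G^0$. It has form (II). Otherwise group the isotypic components into $m\ge2$ blocks that $G$ permutes primitively, and take form (I). In both cases $G^0\subseteq K$.

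We first show that associated elementary subgroups lie in $K$. Only type (O) needs an argument, so let $\g_v=\R\xi$. The involution $s$ fixes $v+N_v^\xi$ pointwise, and $\mu$ is $G^0$-invariant. Hence $s$ fixes $\mu(w)$ for all $w\in V^\xi$. In case (II) these matrices span $A$.

In case (I), any block moved by $s$ has $V_i^\xi=0$, and so lies in the six-dimensional space $N'_v$. If there is such a block, then all blocks are planes, $G^0$ is a torus, and $s$ is a transposition. By primitivity $G$ induces the whole symmetric group $S_m$. The support of $\xi$ is a three-element cocircuit of the matroid of weights, so every triple is a cocircuit. Thus the coordinate axes of $\R^m$ give $m$ distinct lines in the plane $\R^m/\g$. Here $m\ge4$, since $G$ is not almost free. Then $S_m$ would be a quotient of a finite subgroup of $O(2)$, which is impossible.

In case (II), an elementary subgroup of $K$ acts nontrivially on both $V_b$ and $V_b^\perp$. So Lemma \ref{split}, applied to $K$, gives (H1).

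In case (I), suppose each minimal algebra acts on only one block. By Lemma \ref{span}, $V/G^0$ is the product of the $V_i/G^0$, each of dimension at least three. An element with an $l$-cycle on the blocks has a fixed set of codimension at least $3(l-1)$ in this product. For elements of subgroups of types (R) and (P) this codimension is at most $2$ and $4$. So no elementary subgroup moves a block, contrary to irreducibility.

Hence some elementary $E\subseteq K$ acts nontrivially on two blocks. By primitivity, for each $b$ some conjugate of $E$ acts nontrivially on both $V_b$ and $V_b^\perp$. Again Lemma \ref{split} gives (H1).
\end{proof}

\section{Irreducible Identity Component}

Now $G^0$ is irreducible. It is the product of a center of dimension $z\le1$ and simple factors $K_j$. The representation is determined by irreducible complex representations $R_j$ of the $K_j$, with highest weights $\lambda_j$ and dimensions $n_j$. The dimension $D$ of $V$ is $\prod n_j$ if $V$ has real type, and $2\prod n_j$ otherwise. A factor is \emph{standard} if $R_j$ is the defining representation of $SO(n)$, $SU(n)$ or $Sp(n)$.

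\subsection{Factors that contain isotropy}

\begin{lemma}\label{factor}
{\rm(A)} holds if some reducible connected normal subgroup $L$ of $G$ contains a minimal algebra.
\end{lemma}

\begin{proof}
Write $V$ as a sum of $m\ge2$ copies of an irreducible $L$-module $\F^n$ with commutant $\F$. This gives a space $A$ of form (II). Let $\Gamma$ be the complementary factor of $G^0$, which is irreducible on $\F^m$. Let $\xi\neq0$ lie in the minimal algebra. Removing one copy of $\F^n$ lowers $\delta(\xi)$ by the number of planes of $\F^n$ that $\xi$ rotates. So (H1) holds unless $\delta(\xi)=3$ and $\xi$ rotates only one plane. Then the algebra has type (O), and there are two possibilities.

\emph{$L=SO(n)$ with $n\ge3$ and $m=n+1$.} If $O(n)\subseteq G$, then (H1) holds. This covers $n=3$, where $-1\in\Gamma$. So let $m\ge5$. Write $s=s_0\otimes\gamma$. Both factors are involutions, since $m$ or $n$ is odd. Let their eigenspaces have dimensions $a,b$ and $c,d$. If $\gamma$ is scalar, we may take $\gamma=1$. Then $2=\kappa(s)=b(b+1)$, so $s_0$ is a reflection and $O(n)\subseteq G$.

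Otherwise let $q$ be the dimension of the $(-1)$-eigenspace of $\gamma$ on $\mathfrak{so}(m)/\mathrm{Lie}\,\Gamma$. Then
$$2=\kappa(s)=ad+bc-ab-cd+q=(a-c)(a-c+1)+q,$$
so $q\le2$. As $\max(c,d)\ge3$, the Lie algebra of $\Gamma$ contains a nonzero decomposable element $u\wedge u'$. Hence $\Gamma$ is $SO(m)$ or $U(m/2)$. The first gives boundary, and the second has $q\ge3$.

\emph{$L=U(n)$ with $n\ge2$ and $m=n+2$.} Here $s$ is antilinear, so
$$2=\kappa(s)\ge mn-\tfrac12n(n+1)-\tfrac12(\dim\Gamma+\rk\Gamma).$$
This says $\dim\Gamma+\rk\Gamma\ge m^2-m-6$. A proper irreducible subgroup of $SU(m)$ has $\dim+\rk\le m^2/2+m$, which forces $m\le6$. So $\Gamma$ is $SU(m)$, $Sp(2)$, $SO(4)$ or $Sp(3)$. The first two give boundary. In the last two, $V$ is four copies of $\R^4$ or $\HH^3$, and (H1) holds with $\Gamma$ in place of $L$.
\end{proof}

\begin{lemma}\label{real}
Suppose $G^0=L_1L_2$ acts on $V=V_1\otimes_\R V_2$, with both $L_i$ infinite. Then $L_1$ or $L_2$ contains a minimal algebra.
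\end{lemma}

\begin{proof}
Let $f_i$ be the largest dimension of $V_i^\xi$ for $0\ne\xi\in\lf_i$, and assume $f=f_2\ge f_1$. If $f=0$, then both $V_i$ have invariant complex structures and $V$ is reducible. So $f\geq1$. Take $\xi\in\lf_2$ attaining $f$, and take $v$ generic in $V_1\otimes V_2^\xi$.

The $\lf_1$-component of an element of $\g_v$ commutes with the Gram matrix of $v$ on $V_1$, whose nonzero eigenvalues are simple. So it kills a generic subspace of dimension $\min(f,\dim V_1)$. Thus $\g_v\subseteq\lf_2$, unless $f_1=f$ and every $f$-plane of $V_1$ is killed by a nonzero element of $\lf_1$.

In that case let the pointwise stabilizer of an $(f-1)$-plane act on the orthogonal complement. Every vector has infinite isotropy, but no circle fixes a plane. So the identity component has rank one and is $SO(3)$ acting on $\R^3$. Therefore $L_1=SO(f+2)$. If the argument also fails with the factors exchanged, then $G^0=SO(f+2)\cdot SO(f+2)$, which gives boundary.
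\end{proof}

\subsection{Two inequalities}

We now compare sums of squares of weights, following the method of Andreev, Vinberg and Elashvili \cite{AVE}. Normalize each simple factor so that long roots have squared length $2$. Then $\sum_{\alpha>0}\alpha(\xi)^2=h|\xi|^2$, where $h$ is the dual Coxeter number. The \emph{index} $\iota$ of a complex representation is defined by $\sum\nu(\xi)^2=\iota|\xi|^2$, where $\nu$ runs over its weights.

\begin{lemma}\label{lines}
Let $L\subseteq SU(n)$ be connected and semisimple. If every set of $j$ orthogonal lines is preserved, line by line, by some $0\ne\xi\in\lf$, then $j\iota\le h$ for some simple factor of $L$. The same holds with $j=1$ for quaternionic lines in $\HH^k$, $k\ge2$.
\end{lemma}

\begin{proof}
At a principal point $x$ of the flag manifold, the tangent space is $\lf/\lf_x$ plus a trivial module. Let $\xi\in\lf_x$ have eigenvalues $ix_1,\dots,ix_n$, with the first $j$ on the given lines, and components $\xi_l$ in the simple factors. Then
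$$\sum_l h_l|\xi_l|^2\ \ge\sum_{a\le j,\ a<b}(x_a-x_b)^2\ \ge\ j\sum_a x_a^2=j\sum_l\iota_l|\xi_l|^2.$$
In the quaternionic case the weights are $x_1\pm x_a$ for $1<a\le k$, and their squares sum to at least $2\sum x_a^2$.
\end{proof}

Let $\iota_j$ be the index of $R_j$, and set
$$I_j=\frac{D\iota_j}{2n_j},\qquad D_j=\frac{2n_jh_j}{\iota_j},\qquad c_j=\frac{2n_j|\lambda_j|^2}{\iota_j}.$$
The number $I_j$ is an integer, because $V$ is a real representation. For a long coroot $\xi$ of $K_j$ we have $2\le\delta(\xi)\le2I_j-(2h_j-3)$. So $I_j\ge h_j$, or equivalently $D\ge D_j$. Counting the Weyl orbit of $\lambda_j$ gives $c_j\le2n_j-2$, and $c_j\le n_j$ if $R_j$ is self-dual.

\begin{lemma}\label{index}
If $D>D_j$ for all $j$, then
$$\frac{2z}D+\sum_j\frac{c_j}{D-D_j}>\frac13.$$
\end{lemma}

\begin{proof}
Let $\xi\neq0$ lie in a minimal algebra, with central component $\xi_0$. Sum the squares of its rotation numbers on $V$, and subtract those on $\g$. The result is
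\begin{equation}\label{form}
q(\xi)=\tfrac12D\xi_0^2+\sum_j(I_j-h_j)|\xi_j|^2 .
\end{equation}
Let $a$ be the largest rotation number on $V$. Computing in the slice gives $q(\xi)\le3a^2$, with equality only if three planes rotate at speed $a$. On the other hand $a\le|\xi_0|+\sum|\lambda_j||\xi_j|$. By Cauchy--Schwarz, $a^2$ is at most $q(\xi)$ times the left side of the stated inequality. Equality would make each $\xi_j$ a nonzero multiple of an extreme weight. Then at most two planes rotate at speed $a$.
\end{proof}

We also use the table of small representations in \cite{AVE}. The nonstandard representations of complex or quaternionic type with $\iota\le h$ are $\Lambda^2\C^N$ for $N\ge5$, $\Lambda^3\C^6$, the spin representations of $Spin(10)$, $Spin(11)$ and $Spin(12)$, and the smallest representations of $E_6$ and $E_7$. All have $n\ge10$ and $\iota\ge h/2$. So $D_j\le4n_j$ for every nonstandard factor that is not of real type.

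\subsection{Tensor products}

The group $G$ permutes the simple factors, and below \emph{orbit} refers to this action. Each step assumes that the earlier steps do not apply.

\medskip\noindent\textbf{Step 1: real tensor products.}
Suppose $V=V_1\otimes_\R V_2$ as in Lemma \ref{real}, with both $L_i$ normal in $G$. Then Lemma \ref{factor} applies.

If this does not happen and there are at least two orbits, then no factor has real type. Moreover, either some factor has complex type, or $z=0$ and there are exactly two orbits, each giving a tensor factor of quaternionic type.

\medskip\noindent\textbf{Step 2: a normal standard factor $Sp(m)$, $m\ge2$.}
Write $V=\Hom_\HH(\HH^m,\HH^n)$, and let $L\subseteq Sp(n)$ be the complementary factor. Since there is no boundary, $n>m$. Let $v$ be generic of rank $m-1$. If $\g_v\subseteq\mathfrak{sp}(m)$, apply Lemma \ref{factor}. Otherwise every set of $m-1$ orthogonal lines in $\HH^n$ is preserved by a nonzero element of $\lf$. Then for each $j<m$, the action of $Sp(j)\times L$ on $\Hom_\HH(\HH^j,\HH^n)$ has nontrivial principal isotropy. So (H2) holds.

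\medskip\noindent\textbf{Step 3: a normal standard factor $SU(m)$, $m\ge2$, with $V$ of complex type.}
Write $V=\Hom_\C(\C^m,\C^n)$, and let $L\subseteq SU(n)$ be the product of the other simple factors. Since there is no boundary, $n\ge m$ and $L\ne SU(n)$. By Steps 1 and 2, $\C^n$ is not of real type and $L\neq Sp(n/2)$.

First let $n\le m+2$. If $n\le5$, then $L=SU(2)$ acts on $\Sym^3\C^2$, with $\iota=10$, and $m\ge3$ by Step 1. If $n\ge6$, then each factor of $L$ has index $\iota\ge2$ in $\C^n$ and $h\le n-3$. In both cases $(m-2)\iota>h$. By Lemma \ref{lines}, a generic $v$ of rank $m-2$ has $0\ne\g_v\subseteq\uu(m)$. Apply Lemma \ref{factor} to the product of $SU(m)$ and the center.

Now let $n\ge m+3$. Choose $\xi\ne0$ with $\delta(\xi)\le3$. It acts by $v\mapsto\zeta v-v\eta$, with $\eta\in\uu(m)$ and $\zeta\in\lf$. Here $\zeta\ne0$, since otherwise $\delta(\xi)\ge n-m+1$. Let $a_e$ and $b_e$ be the multiplicities of $e$ as an eigenvalue of $\eta$ and of $\zeta$. Delete an eigenvector of $\eta$ with eigenvalue $e$, passing to the action of $U(m-1)\times L$ on $\Hom(\C^{m-1},\C^n)$. This lowers $\delta$ by
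$$(n-m)-(b_e-a_e).$$
Since $\sum_e(b_e-a_e)=n-m$, some choice of $e$ makes this nonnegative. If every choice made it at most one, then $\eta$ would be scalar and $b_e\ge n-1$, so $L=SU(n)$. Hence the first deletion can be chosen to give $\delta\le1$, and later ones can be chosen to keep it so. This proves (H2).

\medskip\noindent\textbf{Step 4: $t\ge2$ simple factors, all of rank one.}
If $\xi_j\ne0$, then $\dim V^\xi\le D/n_j$. So
$$\delta(\xi)\ge\tfrac12D(1-1/n_j)-t.$$
Since some $\delta(\xi)\le3$, we get $D\le12+4t$. After Step 1, this leaves for $(n_j)$ only $(3,3)$, $(4,4)$, $(2,2k)$ with $k\le5$, $(2,2,2)$ and $(2,2,2,2)$. The cases $(2,2)$, $(3,3)$, $(2,4)$ and $(2,2,2,2)$ are isotropy representations of symmetric spaces and have boundary. For $(4,4)$, $(2,8)$ and $(2,10)$, the same estimate gives $\delta(\xi)\ge4$ whenever $\xi_2\ne0$, contrary to Lemma \ref{span}.

For $(2,6)$ we have $G=G^0$. Let $H$ be the product of the first factor and the normalizer of a circle in the second, so that $\chi(G/H)=1$. Under $H$ we have $V=V_1\oplus V_2$, where the circle has weights $\pm1$ on $V_1$ and $\pm3,\pm5$ on $V_2$. The group $H$ is transitive on $S(V_1)$. On $V_2$, the pair of unit quaternions $(j,j)$ is an involution with $\kappa=4-3=1$. So both $S(V_i)/H$ are contractible, and products vanish in $S(V)/H$. By the transfer they vanish in $X$.

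For $(2,2,2)$, let $L$ be the image of $SU(2)^3$. Apply the second map in (\ref{linear}) twice, first with $n=4$ and then with $n=3$. This gives $S(V)/L\cong S^6$. Also $G/L\subseteq SO(3)\times S_3$, where $SO(3)$ comes from the quaternionic scalars. Let $H$ be the preimage of a Sylow $p$-subgroup of $G/G^0$.

If $p$ is odd, then $H$ is linear for one of the complex structures of $V$, and preserves the unit product vectors in $\C^2\otimes\C^2\otimes\C^2$. If $p=2$, then $H$ normalizes a factor, and preserves the unit tensors of rank one in $V=\R^4\otimes\R^4$. Each of these sets is a single $L$-orbit, so $H$ fixes a point of $S^6$. The complement of that point has an acyclic quotient. So products vanish in $S(V)/H$, and hence in $X$ modulo $p$.

\medskip\noindent\textbf{Step 5: at least two orbits, none of them a single standard factor.}
Write $V=V_1\otimes_\F V_2$, with $\F=\C$ or $\HH$, where $V_1$ comes from one orbit. Let $L_i$ be the semisimple group acting on $V_i$. Call $V_i$ \emph{thin} if some factor of $L_i$ has index at most $h$ in $V_i$.

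Suppose $V_1$ is not thin and $\rk L_2\ge2$. Choose $0\ne\xi\in\lf_2$ with $V_2^\xi\ne0$, and take $v$ generic in $V_1\otimes V_2^\xi$. The $\lf_1$-component of an element of $\g_v$ preserves the top eigenline of the Gram matrix. So it is zero by Lemma \ref{lines}, and Lemma \ref{factor} applies. The same holds with the sides exchanged. A side of rank one is not thin, so after Step 4 we may assume that both sides are thin.

On a side with several factors, a nonstandard factor occurs with multiplicity at least four, and a standard factor $K_j$ with multiplicity at least $n_j$. So a thin side is either one of the small representations listed above, or $\C^k\otimes\C^k$ for $SU(k)^2$ with $k\ge3$. If its complex dimension is $n$, then $n\ge9$, its factors have $D_j\le4n$, and their $c_j$ sum to at most $2n$. For $\F=\C$ the sum in Lemma \ref{index} is thus at most $\frac17+\frac17+\frac1{81}$. For $\F=\HH$ both dimensions are at least $20$, and the sum is at most $\frac14$. Both bounds contradict the lemma.

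\medskip\noindent\textbf{Step 6: tensor powers.}
There now remains one orbit of $t$ factors, each with $n_j=n$, together with at most a central circle or one standard $Sp(1)$. In this step $t\ge2$, so the factors have rank at least two.

Let $t=2$. Standard factors give boundary. If the factors have real type, then one of them contains a minimal algebra by Lemma \ref{real}. As in Lemma \ref{factor}, that factor either contains the rotations of a plane or has boundary on $n-1$ copies of $\R^n$. Either way it is $SO(n)$, using Lemma \ref{square} in the second case.

For nonstandard quaternionic factors $n\ge14$, and the sum in Lemma \ref{index} is at most $2/(n-4)$. For nonstandard complex factors with $n\ge10$ it is at most $(2n-2)/(n^2-2n)+1/n^2$. For $\Sym^2\C^3$ we have $c_j=32/5$, $D_j=36/5$ and $D=72$. All three sums are less than $\frac13$.

Let $t\ge3$. For self-dual factors $D_j\le n(n+2)$, and the sum is at most $\frac16$. For complex factors $D_j\le2n^2$, and the sum is at most $3/n^2+z/n^3$. For $n=3$ and $t\ge4$ it is less than $\frac18$. This leaves only $U(1)\cdot SU(3)^3$. By Lemma \ref{lines}, a generic vector in $\C^2\otimes\C^9$ has a circle as the identity component of its isotropy group. That circle has $\delta=7$, which is impossible.

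\subsection{One simple factor}

Finally, $G^0$ is a simple group $L$, possibly multiplied by $U(1)$ or a standard $Sp(1)$. We drop the subscript $j$.

Suppose $\rk L=1$. The case with $Sp(1)$ was done in Step 4. If there is a center, then by Step 1 the group is $U(2)$ acting on $\Sym^k\C^2$ with $k$ odd. Here $\delta\ge k-1$ and $k=1$ gives boundary, so $k=3$ and $\dim X=3$. Otherwise $SO(3)$ acts on $\R^{2l+1}$, with $\delta=l-1\in\{2,3\}$. For $l=3$ we again have $\dim X=3$.

For $l=4$, the elements of $G\subseteq\{\pm1\}\times SO(3)$ outside $SO(3)$ have odd $\kappa$, and so lie in no elementary subgroup. Thus $G=SO(3)$. The subgroup $O(2)$ fixes a nonzero vector, so $S(V)/O(2)$ is a suspension. Since $\chi(SO(3)/O(2))=1$, products vanish in $X$.

Now suppose $\rk L\ge2$. We show that this cannot occur. Put $\epsilon=0$, $1/n$ or $1/(n-4)$ when $R$ has real, complex or quaternionic type. We have $I=\iota/2$ in the first case and $I=\iota$ in the others. By Lemma \ref{index},
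\begin{equation}\label{simple}
I=h,\qquad\text{or}\qquad I>h\ \text{ and }\ \frac{|\lambda|^2}{I-h}+\epsilon>\frac13 .
\end{equation}
Recall that $\iota=n(\lambda,\lambda+2\rho)/\dim L$, where $\rho$ is half the sum of the positive roots, and that $2(\lambda,\rho)\ge h-1$. So (\ref{simple}) forces $n<6\dim L$. Its solutions can be read from Weyl's dimension formula or from the tables of \cite{MP}. They fall into three lists.

The first list consists of representations with boundary. The adjoint representations, the traceless part of $\Sym^2\R^N$, $\Lambda^4\C^8$, the $42$-dimensional representation of $Sp(4)$ and the half-spin representation of $Spin(16)$ come from symmetric spaces. For $\Sym^2\C^N$, $\Lambda^3\C^6$ and the quaternionic $14$-dimensional representation of $Sp(3)$, we have $\delta(\xi)\le1$ with $\xi=(1,-1,0,\dots)$, $(1,1,0,0,-1,-1)$ and $(1,1,0)$ respectively.

In the second list $\delta\ge4$ everywhere, so there is no minimal algebra.
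\begin{itemize}
\item $SU(3)$, $n=10$. The weights form a triangle. An affine line contains at most three of them, except for the edges, which contain four and are parallel to roots. So $\delta\ge\min(7-3,\,6-2)$.
\item $SO(5)$, $n=30$; $SO(7)$, $n=35$; $G_2$, $n=27$. These have real type, and every root is a weight. After one copy of each root is removed, $10$, $7$ and $6$ pairs of nonzero weights remain. At most $3$, $3$ and $2$ of them lie in a hyperplane.
\end{itemize}

The third list has nine members.
\begin{center}
\begin{tabular}{llccc}
$L$ & $n$ & $I-h$ & $|\mathrm{tr}|\le$ & $\kappa\ge$\\ \hline
$SU(3)$ & $15$ and $15$ (complex) & $17$, $32$ & $3$ & $8$\\
$SU(4)$ & $20$ and $20$ (complex) & $9$, $17$ & $6$ & $6$\\
$SU(5)$ & $35$ (complex) & $23$ & $13$ & $10$\\
$SU(7)$ & $35$ (complex) & $3$ & $5$ & $6$\\
$Spin(14)$ & $64$ (complex) & $4$ & $8$ & $8$\\
$Sp(2)$ & $16$ (quaternionic) & $9$ & $0$ & $8$\\
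$Spin(15)$ & $128$ (real) & $3$ & $0$ & $8$
\end{tabular}
\end{center}
The fourth column bounds the trace on $R$ of a noncentral element of $L$ with central square. The fifth bounds $\kappa$ on all involutions of $G$, as follows. In the complex cases, a linear involution has $\kappa\ge n-|\mathrm{tr}|-p$, where $p=4,8,12,24,48$ is the largest dimension of an inner symmetric space of $L$. An antilinear one has $\kappa\ge n-1-\frac12(\dim L+\rk L)$. The last two entries are $16-6-2$ and $64-56$.

A minimal algebra of type (C) or (O) gives an involution with $\kappa\le4$, which the table excludes. In type (Q) the form (\ref{form}) vanishes on $\xi$, but here it is positive definite. In type (S), a coroot $\xi$ of $\g_v$ has $q(\xi)=16$, and each $|\xi_j|^2$ is an even integer. For $Sp(1)\cdot Sp(2)$ both coefficients of $q$ are divisible by three. In the other cases $I-h$ must divide $8$. This leaves $Spin(14)$ with $|\xi|^2=4$. Its rotation numbers are then at most $\sqrt7$, whereas type (S) has rotation number $3$. This completes the proof of (A).

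\section{Manifolds}

We first finish the induction.

\begin{proof}[Proof of {\rm(B)}]
For finite groups this is Theorem \ref{lange}, so let $G$ be infinite. By induction $G_*$ is generated by elementary subgroups. The group $G/G_*$ acts freely on $Y=S(V)/G_*$.

Suppose $G$ is almost free. By Lemma \ref{rankone}, $\chi(X)=2$ and $\chi(S(V)/G_*G^0)\le3$. The second space covers the first, so $G=G_*G^0$. In types (C) and (Q), $G^0$ is elementary. In type (S), the normal subgroup $G_*$ contains an element of order three of $G^0$. In type (O), it contains an element inverting $G^0$. In these last two cases it follows that $G^0\subseteq G_*$.

Suppose $G$ is not almost free. Then $G^0\subseteq G_*$ by Lemma \ref{span}. So $Y$ is a finite cover of $X$, and it is a homology sphere by (A). Assume $G\ne G_*$. We argue as in \cite[Section 3]{L2}. The group $G/G_*$ has periodic cohomology, and its homology vanishes in degrees $0<i<\dim X$. It is therefore some $SL_2(p)$ with $p\ge5$. These groups have $H_3\ne0$, so $\dim X=3$.

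In this dimension every minimal algebra has type (C). It gives a point of $Y$ whose space of directions is a quotient of $S^3/U(1)$, and so has diameter at most $\pi/2$. A nonnegatively curved three-dimensional Alexandrov space has at most eight such points \cite[Theorem 1.6]{Leb}. But $SL_2(p)$ permutes them freely. Hence $G=G_*$.
\end{proof}

\begin{theorem}\label{main}
Let $G\subseteq O(V)$ be any closed subgroup. The following are equivalent.
\begin{enumerate}
\item\label{gen} Every isotropy group, including $G$ itself, is generated by the elementary subgroups it contains.
\item\label{hom} $V/G$ is a homology manifold.
\item\label{top} $V/G$ is homeomorphic to a Euclidean space, or $G$ is a Poincar\'e group and $V=\R^4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (\ref{top}) implies (\ref{hom}). Applying (B) to each slice shows that (\ref{hom}) implies (\ref{gen}).

Assume (\ref{gen}). A principal isotropy group contains no elementary subgroup, so it is trivial. The slice representations $(\Z_2,\R)$, $(U(1),\C)$ and $(Sp(1),\HH)$ contain none either, so $V/G$ has no boundary. Condition (\ref{gen}) passes to slices, so $X$ is a homology manifold by induction. If $G=G_*$, then (A) gives (\ref{hom}).

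Otherwise some elementary subgroup fixes no nonzero vector. It is then open in $G$, and $V=W$. In type (R), $X$ is a circle. In the other types $\pi_1(X)$ is generated by perfect subgroups, so $H_1(X)=0$. Since $X$ has dimension at most three or is a finite quotient of $S^4$, it is a homology sphere. This proves (\ref{hom}).

Finally assume (\ref{hom}). By Theorem \ref{lange} we may take $G$ to be infinite, so $\dim V/G\ge3$. The proof of (B) shows that $G=G_*G^0$, so $X$ is simply connected. The link of every other point of $V/G$ is the suspension of a connected space, and is simply connected too. A polyhedral homology manifold whose vertex links are simply connected is a topological manifold. This is the theorem of Cannon and Edwards \cite{Can}, together with the Poincar\'e conjecture when the dimension is four. An open cone that is a manifold is a Euclidean space.
\end{proof}

The cone over Poincar\'e's homology sphere is not a topological manifold. So the slice theorem gives the answer to our opening question.

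\begin{corollary}
Let a compact Lie group $G$ act smoothly on a connected manifold $M$ without boundary. For $x\in M$, let $H_x\subseteq O(N_x)$ be the image of the slice representation. Then $M/G$ is a topological manifold without boundary if and only if every $H_x$ is generated by elementary subgroups and no $(H_x,N_x)$ is a Poincar\'e group acting on $\R^4$.
\end{corollary}

For a torus, the subgroups of type (C) correspond to the two-element cocircuits of the matroid of weights. This is the source of the direct sums of circuits in \cite{HS}. For $O(n)$ acting on $n+1$ copies of $\R^n$, the reflections have type (R) and generate every isotropy group, so the quotient is a manifold. For $SO(n)$ with $n\ge2$ it is not, because one isotropy group is a circle with three weights.

For finite groups, Theorem \ref{lange} shows that generation by rotations need only be checked for $G$ itself. We do not know whether the same is true in general.

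\begin{prob}
Suppose $V/G$ has no boundary and $G$ is generated by elementary subgroups. Is every isotropy group generated by elementary subgroups?
\end{prob}

\end{document}
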